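\documentclass[11pt,leqno]{article}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ones}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\lca}{\operatorname{lca}}
\newcommand{\KL}[2]{\mathrm{KL}(#1\,\|\,#2)}
\newcommand{\mtsp}{\textsf{Metric-TSP}}
\newcommand{\ecss}{\textsf{2ECSS}}

\title{Approximating the Held--Karp Bound for Metric TSP\\
in $\tO(m/\eps)$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an approximation scheme for the Held--Karp bound whose running time
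is nearly linear in the size of the graph and linear in $1/\eps$. For an
undirected graph with $n$ vertices, $m$ edges and positive edge costs, it
finds with high probability a $(1+\eps)$-approximation to the Held--Karp
bound of the shortest path metric, and a corresponding LP solution, in
$O(m\log^4 n/\eps)$ time. The best previous bound was
$O(m\log^4 n/\eps^2)$, due to Chekuri and Quanrud. The algorithm also runs in
parallel with $\tO(m/\eps)$ work and $\tO(1/\eps)$ depth, which improves on
the $\tO(m/\eps^4)$ work and $\tO(1/\eps^4)$ depth of Koh, Weinstein and
Yingchareonthawornchai.
\end{abstract}

\section{Introduction}\label{sec:intro}

The \emph{Traveling Salesman Problem} has long served as a test case for
methods in combinatorial optimization. This paper concerns its metric
version. An instance of \mtsp{} is a connected undirected graph $G=(V,E)$
with costs $c\in\R_{>0}^E$, and one asks for a cheapest closed walk through
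all the vertices. Equivalently, one asks for a cheapest Hamiltonian cycle in
the shortest path metric of $G$. The graph may be much smaller than the
metric it describes, so running times are measured in terms of $m=|E|$ as
well as $n=|V|$.

The standard lower bound on the cost of a tour is the value of the Subtour
Elimination LP of Dantzig, Fulkerson and Johnson \cite{DFJ54}. This LP
minimizes the cost of a nonnegative weighting of the pairs of vertices in
which each vertex has degree $2$ and each cut has weight at least $2$. Its
value is called the \emph{Held--Karp bound} \cite{HK70}. For $S\subseteq V$,
let $\partial(S)$ be the set of edges with exactly one end in $S$. A
\emph{cut} is a set $\partial(S)$ with $\emptyset\ne S\ne V$. By results of
Cunningham (see \cite{MMP90}) and of Goemans and Bertsimas \cite{GB93}, the
Held--Karp bound of the shortest path metric equals the value of a covering
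LP on $G$ itself:
\[
  \ecss(G,c)=\min\Bigl\{\ip{c}{y} \;:\; y\in\R_{\ge0}^E,\quad
  \sum_{e\in C}y_e\ge 2\ \text{ for every cut } C\Bigr\}.
\]

\paragraph{On solving the LP quickly.}
The LP is used both in exact codes and in approximation algorithms. For
example, the algorithm of Karlin, Klein and Oveis Gharan \cite{KKO21}, the
first with ratio below $3/2$, begins by solving it. Plotkin, Shmoys and
Tardos \cite{PST95} computed a $(1+\eps)$-approximation in
$O(n^4\log^6 n/\eps^2)$ time. Garg and Khandekar (see \cite{Kha04}) reduced
this to $O(m^2\log^2 m/\eps^2)$, and Chekuri and Quanrud \cite{CQ17} to
$O(m\log^4 n/\eps^2)$. Koh, Weinstein and Yingchareonthawornchai \cite{KWY25}
gave a parallel algorithm with $\tO(m/\eps^4)$ work and $\tO(1/\eps^4)$
depth.\footnote{The notation $\tO$ hides factors polylogarithmic in $m$ and
$1/\eps$. ``With high probability'' means with probability $1-n^{-a}$ for any
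desired constant $a$. As in \cite{CQ17}, arithmetic operations and
exponentials have unit cost. Appendix~\ref{app:precision} shows that
$O(\log n)$-bit floating point numbers suffice for the iterative algorithm.}
To our knowledge the last two results are the best known. When the constraint
matrix of a covering LP is given explicitly, time nearly linear in its size
and in $1/\eps$ has been possible for a decade \cite{AO15,WRM16}. This raises
the question of whether the same rate can be reached for the exponentially
many constraints of \ecss.

\paragraph{The main result.}
We show that it can, with no increase in the logarithmic factors.

\begin{theorem}\label{thm:main}
Let $G$ be a connected undirected graph with $n$ vertices, $m$ edges and
positive costs $c$, and let $\eps\in(0,1)$. There is a randomized algorithm
that runs in $O(m\log^4 n/\eps)$ time and with high probability returns a
feasible solution to $\ecss(G,c)$ whose cost is at most $1+\eps$ times the
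Held--Karp bound. It can be implemented in parallel with $\tO(m/\eps)$ work
and $\tO(1/\eps)$ depth.
\end{theorem}

The theorem saves a factor of $1/\eps$ in sequential time and, up to
logarithms, a factor of $1/\eps^3$ in both parallel work and depth. When the
metric is given as an $n\times n$ table, the time is $O(n^2\log^3 n/\eps)$
(Remark~\ref{rem:dense}).

\subsection{Design of the algorithm}

The multiplicative weight update (MWU) algorithms of \cite{CQ17,KWY25} keep
weights on the edges and search for light cuts. They pass through about
$\log(n)/\eps^2$ epochs, each of which raises the minimum cut by a factor of
$1+\eps$ and reads the whole graph. Our algorithm does not search for cuts.
It gives an exponential weight to every member of a family of about
$n^2\log n$ cuts, and updates all these weights at once. There are three
ingredients.

The first is an optimistic MWU method for covering LPs that needs only
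$\tO(1/\eps)$ iterations. In each iteration the weight of a cut $C$ has the
form $e^{s-w(C)}$ for a scalar $s$ and a vector $w\in\R^E$, so the weights
need not be stored. The method only asks for the \emph{load} of each edge,
which is the total weight of the cuts containing it.

The second is a choice of family. Given a feasible solution, Karger's tree
packing \cite{Kar00} produces $O(\log n)$ spanning trees such that every
nearly tight cut has at most two edges in one of the trees. We solve the LP
restricted to the cuts with this property, and move one fifth of the way
toward its solution. The omitted cuts have enough slack to survive the move,
and the error shrinks by a constant factor. Thus $O(\log(1/\eps))$ tree
packings suffice, and the constraints stay fixed during each run of the MWU
method.

The third computes the loads. For one tree, we evaluate the sum of
$e^{-w(C)}$ over all $\Theta(n^2)$ cuts with at most two tree edges by a
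circuit of size $O(m\log n)$ and depth $O(\log n)$. The loads are read off
from the gradient of this circuit. It matters that the evaluation is exact,
since estimating the loads to accuracy $\eps$ by independent sampling would
cost a further factor of $1/\eps^2$.

\subsection{Related work}

For explicit packing and covering LPs, the $1/\eps$ rate was obtained through
randomized coordinate descent by Allen-Zhu and Orecchia \cite{AO15} and by
Wang, Rao and Mahoney \cite{WRM16}. Very recently, Diakonikolas and Kornowski
\cite{DK26} gave a width-independent parallel solver that uses $\tO(1/\eps)$
matrix-vector products. Theorem~\ref{thm:solver} below has the same rate, and
we do not claim that rate as new. A black-box use of their result does not
give Theorem~\ref{thm:main}, because a single matrix-vector product has
$\Omega(n^2)$ entries even for our restricted LPs. We therefore prove a
version with the features we need: row weights in exponential form, inexact
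loads, and explicit logarithmic factors. Its update rule is an entropic case
of the primal-dual method of Chambolle and Pock \cite{CP16}, and is closely
related to optimistic mirror descent \cite{RS13}. The contributions specific
to this paper are the second and third ingredients and the resulting theorem.

The use of tree packings for the Held--Karp bound, including their reuse over
many iterations, is due to Chekuri and Quanrud \cite{CQ17}. That approach has
been extended to the $k$-edge-connected spanning subgraph LP by Chalermsook
et al.\ \cite{CHN22}, to the parallel setting \cite{KWY25}, and to streaming
by Alipour \cite{Ali26}. In all of these the dependence on $1/\eps$ is at
least quadratic.

Finding the \emph{lightest} cut with at most two edges in a given tree is
well studied \cite{Kar00,MN20}, and Gawrychowski, Mozes and Weimann
\cite{GMW20} do it in $O(m\log n)$ time. Our circuit for the \emph{sum}
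starts from Karger's formulas for the weights of these cuts. It uses a
balanced decomposition of the kind found in tree contraction and top trees
\cite{MR85,AHLT05}, and reverse-mode differentiation \cite{BS83}. Simulating
MWU on a large structured set through its generating function is an idea from
online learning; see Takimoto and Warmuth \cite{TW03} and, for optimistic
updates, Farina et al.\ \cite{FLLK22}.

\paragraph{Organization.}
Section~\ref{sec:mwu} analyzes the MWU method for a general covering LP.
Section~\ref{sec:rounds} reduces \ecss{} to a short sequence of restricted
LPs, and Section~\ref{sec:sum} computes the loads for these LPs. The three
sections are nearly independent. Section~\ref{sec:proof} combines them to
prove Theorem~\ref{thm:main}.

\section{An optimistic MWU algorithm}\label{sec:mwu}

For a vector $y$ and a set $F$ of coordinates we write
$y(F)=\sum_{e\in F}y_e$, and for $y\ge0$ we write $|y|$ for the sum of all
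its coordinates. Exponentials, logarithms and products of vectors are taken
coordinatewise.

Let $A\in[0,W]^{N\times m}$ with $W\ge1$, and consider the covering LP
\[
  \val(A)=\min\{|y| : Ay\ge\ones,\ y\ge0\}.
\]
We access $A$ only through a \emph{$\delta$-accurate load oracle}. A query is
a pair $(s,w)\in\R\times\R^m$. It defines the row weights
$x=\exp(s\ones-Aw)$, and the oracle returns a vector $\ell$ with
$\|\ell-A^\top x\|_\infty\le\delta$.

\begin{theorem}\label{thm:solver}
Suppose that $\val(A)\le1$ and $0<\delta\le1/20$. The algorithm in
Figure~\ref{fig:solver} makes
\[
  K=O\bigl(\log(m/\delta)\log(mNW/\delta)/\delta\bigr)
\]
calls to a $\delta$-accurate load oracle, with $O(m)$ further work and $O(1)$
further depth per call. It returns $y\ge0$ with $Ay\ge\ones$ and
$|y|\le\val(A)+10\delta$. In each query, $|s|$, $\|w\|_\infty$ and $|x|$ are
at most $K$, provided that the earlier answers were $\delta$-accurate.
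\end{theorem}

\begin{figure}[t]
\centering
\fbox{\begin{minipage}{0.92\textwidth}
\textsf{optimistic-cover}$(A,\delta)$
\begin{enumerate}
\item Set $\theta=\delta/m$, \ $\Lambda=\ln(1/\theta)$, \ $L=4+3\Lambda$, \
  $\eta=1/(3L)$, \ $y^0=\theta\ones$, and
  \[ K=\bigl\lceil 2\ln(4mNW/\delta)/(\eta\delta)\bigr\rceil. \]
\item For $t=1,\dots,K$:
  \begin{enumerate}
  \item Let $\ell^t$ be the answer of the oracle to the query
    \[ s=\eta t-\ln(NW),\qquad
       w=\eta\Bigl(y^{t-1}+\sum_{k=1}^{t-1}y^k\Bigr). \]
  \item For each $e$, let $y^t_e$ be the point of $[\theta,1]$ nearest to
    $y^{t-1}_e\exp\bigl(\eta(\ell^t_e-1)\bigr)$.
  \end{enumerate}
\item Return $\bar y/(1-\delta)$, where $\bar y=\frac1K\sum_{t=1}^K y^t$.
\end{enumerate}
\end{minipage}}
\caption{The covering algorithm. The extra copy of $y^{t-1}$ in the query is
a prediction of $y^t$.}
\label{fig:solver}
\end{figure}

The remainder of this section proves the theorem. Put $\tau=\eta K$, and note
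that $\eta\le1/12$. Define
\[
  g^t=\eta(\ones-Ay^t),\qquad q^0=\frac{\ones}{NW},\qquad
  q^t=q^{t-1}e^{g^t},\qquad x^t=q^{t-1}e^{g^{t-1}}.
\]
Here $q^t$ is the usual vector of MWU weights, and $x^t$ is the vector of row
weights defined by the $t$-th query. Let $p^t=A^\top x^t$ be the true loads,
so that $\|\ell^t-p^t\|_\infty\le\delta$. Our potential is $\Phi^t=|q^t|$.
Distances between positive vectors are measured by
\[
  \KL{u}{y}=\sum_e\bigl(u_e\ln(u_e/y_e)-u_e+y_e\bigr)\ge0.
\]

\paragraph{Bounding the loads.}
The step size does not depend on $W$. This is possible because a load can
only grow slowly, while a large load makes its variable grow quickly.

\begin{lemma}\label{lem:loads}
For all $t\ge1$ and all $e$ we have
$\frac12y^{t-1}_e\le y^t_e\le\frac32y^{t-1}_e$. If $y^t_e\ne y^{t-1}_e$, then
$p^t_e\le L$.
\end{lemma}

\begin{proof}
We have $\ell^t_e\ge-\delta$, and rounding into $[\theta,1]$ only moves a
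value toward $y^{t-1}_e$. Hence
$y^t\ge e^{-\eta(1+\delta)}y^{t-1}\ge y^{t-1}/2$. Consequently
\[
  x^{t+1}=x^t\exp\bigl(\eta(\ones-A(2y^t-y^{t-1}))\bigr)\le e^\eta x^t,
  \qquad\text{and so}\qquad p^{t+1}\le(1+\tfrac32\eta)\,p^t.
\]
We show by induction on $t$ that
\begin{equation}\label{eq:invariant}
  y^{t-1}_e<1\quad\Longrightarrow\quad p^t_e\le4+3\ln(y^{t-1}_e/\theta).
\end{equation}
For $t=1$ this holds because $p^1_e\le e^\eta$. For the step from $t$ to
$t+1$, assume $y^t_e<1$. If $p^t_e\le3$, then $p^{t+1}_e\le4$ and we are
done. If $p^t_e>3$, then $\ell^t_e-1\ge p^t_e/2>0$. The update therefore
increased the variable, and no rounding took place since $y^t_e<1$. So
$y^{t-1}_e<1$ and $\ln(y^t_e/y^{t-1}_e)\ge\eta p^t_e/2$. By the induction
hypothesis,
\[
  p^{t+1}_e\le p^t_e+\tfrac32\eta p^t_e
  \le p^t_e+3\ln(y^t_e/y^{t-1}_e)\le4+3\ln(y^t_e/\theta).
\]
This proves \eqref{eq:invariant}.

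Now suppose $y^t_e\ne y^{t-1}_e$. If $y^{t-1}_e<1$, then $p^t_e\le L$ by
\eqref{eq:invariant}. If $y^{t-1}_e=1$, then the variable decreased, so
$\ell^t_e<1$ and $p^t_e<1+\delta\le L$. In both cases $\ell^t_e-1\le L$, and
hence $y^t_e\le e^{1/3}y^{t-1}_e\le\frac32y^{t-1}_e$.
\end{proof}

\paragraph{Bounding the potential.}
We next bound the error caused by predicting $y^t$ by $y^{t-1}$. Rows that
are covered at least twice contribute no error. For the other rows, the error
is paid for by the movement of $y$.

\begin{lemma}\label{lem:potential}
For all $t\ge1$ we have
$\Phi^t-\Phi^{t-1}\le\ip{x^t}{g^t}+\KL{y^t}{y^{t-1}}$.
\end{lemma}

\begin{proof}
Fix a row $i$. Write $a=(Ay^t)_i$, $a'=(Ay^{t-1})_i$, $g=\eta(1-a)$ and
$g'=\eta(1-a')$. By Lemma~\ref{lem:loads}, $a'/2\le a\le3a'/2$. The row
contributes $q^{t-1}_i\psi(g)$ to $\Phi^t-\Phi^{t-1}-\ip{x^t}{g^t}$, where
\[
  \psi(r)=e^r-1-re^{g'}.
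\]

Suppose first that $a'\ge2$. Then $0\le a-1\le2(a'-1)$, that is,
$2g'\le g\le0$. The function $\psi$ is convex, $\psi(0)=0$, and
$\psi(2g')=2e^{g'}(\sinh g'-g')\le0$. Hence $\psi(g)\le0$.

Suppose next that $a'<2$, and let $\Delta=g-g'$. Then $|\Delta|\le\eta\le1$,
and
\[
  \psi(g)=e^{g'}(e^\Delta-1-\Delta)+\bigl(e^{g'}(1-g')-1\bigr)
  \le e^{g'}\Delta^2.
\]
Put $\sigma_e=(y^t_e-y^{t-1}_e)^2/y^{t-1}_e$. By Cauchy--Schwarz,
$\Delta^2\le\eta^2a'\sum_eA_{ie}\sigma_e$. So the row contributes at most
$2\eta^2x^t_i\sum_eA_{ie}\sigma_e$.

Sum over the rows. Since $p^t_e\le L$ whenever $\sigma_e\ne0$, we obtain
\[
  \Phi^t-\Phi^{t-1}-\ip{x^t}{g^t}\le2\eta^2\sum_ep^t_e\sigma_e
  \le2\eta^2L\sum_e\sigma_e.
\]
Taylor's theorem gives
$\alpha\ln(\alpha/\beta)-\alpha+\beta\ge
(\alpha-\beta)^2/(2\max\{\alpha,\beta\})$ for $\alpha,\beta>0$. Together with
$y^t\le\frac32y^{t-1}$, this yields $\sum_e\sigma_e\le3\,\KL{y^t}{y^{t-1}}$.
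The lemma follows because $6\eta^2L=2\eta\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solver}]
Take an optimal solution and raise every coordinate that is below $\theta$ to
$\theta$. Since $\val(A)\le1$, the result $u$ lies in $[\theta,1]^m$. It
satisfies $Au\ge\ones$ and $|u|\le\val(A)+\delta\le2$.

The vector $y^t$ minimizes $\eta\ip{\ones-\ell^t}{y}+\KL{y}{y^{t-1}}$ over
$y\in[\theta,1]^m$. First-order optimality gives
\begin{equation}\label{eq:prox}
\begin{aligned}
  \eta\ip{\ones-\ell^t}{y^t-u}&\le\ip{\ln y^t-\ln y^{t-1}}{u-y^t}\\
  &=\KL{u}{y^{t-1}}-\KL{u}{y^t}-\KL{y^t}{y^{t-1}}.
\end{aligned}
\end{equation}
From $Au\ge\ones$ and the accuracy of the oracle,
\begin{equation}\label{eq:gain}
  \ip{x^t}{g^t}\le\eta\ip{p^t}{u-y^t}
  \le\eta\ip{\ones-\ell^t}{y^t-u}+\eta(1+\delta)|u|-\eta(1-\delta)|y^t|.
\end{equation}
Substitute \eqref{eq:prox} and \eqref{eq:gain} into
Lemma~\ref{lem:potential}. The terms $\KL{y^t}{y^{t-1}}$ cancel. Summing over
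$t\le k$ gives, for $0\le k\le K$,
\[
  \Phi^k+\eta(1-\delta)\sum_{t=1}^k|y^t|
  \le\Phi^0+\KL{u}{y^0}+\tau(1+\delta)|u|.
\]
We have $\Phi^0\le1$ and $\KL{u}{y^0}\le\Lambda|u|\le2\Lambda$. By the choice
of $K$ we have $\delta\tau\ge2\ln(4mNW/\delta)\ge1+2\Lambda$. Also
$(1+\delta)|u|\le\val(A)+3\delta$. Therefore
\begin{equation}\label{eq:master}
  \Phi^k+\eta(1-\delta)\sum_{t=1}^k|y^t|\le\tau(\val(A)+4\delta)\le2\tau.
\end{equation}

\emph{Cost.} For $k=K$, inequality \eqref{eq:master} gives
$(1-\delta)|\bar y|\le\val(A)+4\delta$. Since $(1-\delta)^{-2}\le1+3\delta$,
the output has cost at most
$(1+3\delta)(\val(A)+4\delta)\le\val(A)+10\delta$.

\emph{Feasibility.} For each row $i$ we have
$(NW)^{-1}\exp\bigl(\tau(1-(A\bar y)_i)\bigr)=q^K_i\le2\tau$. Hence
\[
  \tau\bigl(1-(A\bar y)_i\bigr)\le\ln(2\tau NW)
  =\ln(4NW/\delta)+\ln(\delta\tau/2)\le\delta\tau,
\]
and so $A\bar y\ge(1-\delta)\ones$.

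\emph{Size of the queries.} Both $|s|$ and $\|w\|_\infty$ are at most
$\tau\le K$. Inequality \eqref{eq:master} for $k=t-1$ uses only the first
$t-1$ answers, and it gives $|x^t|\le e^\eta\Phi^{t-1}\le3\tau\le K$.
\end{proof}

\section{Tree packings and rounds}\label{sec:rounds}

We return to the graph. Call $y\in\R_{\ge0}^E$ a \emph{cover} if $y(C)\ge1$
for every cut $C$, and let $\opt$ be the least cost of a cover. The feasible
solutions of \ecss{} are the covers multiplied by two, so the Held--Karp
bound is $2\,\opt$. The following standard fact provides a starting point.

\begin{lemma}\label{lem:mst}
If $B$ is the cost of a minimum spanning tree, then $B/2\le\opt\le B$.
\end{lemma}

\begin{proof}
The indicator vector of the tree is a cover. For $r\ge0$, let $\kappa(r)$ be
the number of components of $(V,\{e:c_e\le r\})$. The tree has $\kappa(r)-1$
edges of cost above $r$. If $\kappa(r)\ge2$, summing the constraints for the
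components shows that any cover puts weight at least $\kappa(r)/2$ on edges
of cost above $r$. Now integrate over $r$.
\end{proof}

\paragraph{Tree packings.}
A cut \emph{$2$-respects} a spanning tree if it contains at most two edges of
the tree. We use the following theorem of Karger. The form for near-minimum
cuts appears in \cite[Section~3]{CQ17}, and the parallel form in
\cite[Theorem~2.3]{KWY25}.

\begin{theorem}[\cite{Kar00}]\label{thm:karger}
Given a graph with nonnegative edge weights and minimum cut value
$\lambda>0$, one can compute $O(\log n)$ spanning trees such that, with high
probability, every cut of weight at most $\frac54\lambda$ $2$-respects one of
them. This takes $O(m\log^3n)$ time, or $\tO(m)$ work and polylogarithmic
depth.
\end{theorem}

Let $T$ be a rooted spanning tree, and let $D(v)$ be the set of descendants
of $v$, including $v$. For each ordered pair $(u,v)$ of non-root vertices,
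define
\[
  C^T_{uv}=\begin{cases}
    \partial\bigl(D(u)\mathbin{\triangle}D(v)\bigr)&\text{if }u\ne v,\\
    \partial\bigl(D(u)\bigr)&\text{if }u=v.
  \end{cases}
\]
The vertex set in each case is nonempty and omits the root, so $C^T_{uv}$ is
a cut. Its tree edges are the parent edges of $u$ and $v$. A cut is
determined by its tree edges, so the $C^T_{uv}$ are exactly the cuts that
$2$-respect $T$. A cut may be listed more than once, within one tree or
across several trees. This only repeats a constraint.

\paragraph{Rounds.}
A \emph{round} takes a cover $y$ and a parameter $\rho\in(0,1]$, and does the
following.
\begin{enumerate}
\item Apply Theorem~\ref{thm:karger} with weights $y$ to obtain trees
  $T_1,\dots,T_h$.
\item Find $z\ge0$ with $\ip{c}{z}\le(1+\rho/2)\,\opt$ such that $z(C)\ge1$
  for every cut $C$ that $2$-respects one of the trees.
\item Return $y'=\frac45y+\frac15z$.
\end{enumerate}
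The vector $z$ need not be a cover, but the mixture is.

\begin{lemma}\label{lem:round}
If $y$ is a cover and the trees have the property in
Theorem~\ref{thm:karger}, then $y'$ is a cover. If
$\ip{c}{y}\le(1+\rho)\,\opt$, then $\ip{c}{y'}\le(1+\frac9{10}\rho)\,\opt$.
\end{lemma}

\begin{proof}
Let $C$ be a cut. If $y(C)\ge5/4$, then $y'(C)\ge\frac45y(C)\ge1$. Otherwise
$C$ $2$-respects one of the trees, because the minimum cut under $y$ is at
least $1$. Then $y(C)\ge1$ and $z(C)\ge1$, so $y'(C)\ge1$. The bound on the
cost follows from $\frac45\rho+\frac15\cdot\frac\rho2=\frac9{10}\rho$.
\end{proof}

\section{Summing over the cuts of a tree}\label{sec:sum}

Step~2 of a round will use Theorem~\ref{thm:solver}, so we need a load
oracle. Fix a rooted spanning tree $T$, and write $C_{uv}$ for $C^T_{uv}$.
Unless stated otherwise, $u$ and $v$ range over the non-root vertices. For
$w\in\R^E$ define
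\[
  Z(w)=\sum_{u,v}e^{-w(C_{uv})},\qquad
  Z_e(w)=\sum_{u,v\,:\,e\in C_{uv}}e^{-w(C_{uv})}
  =-\frac{\partial Z}{\partial w_e}(w).
\]

\begin{lemma}\label{lem:oracle}
After $O(m\log^2n)$ time for preprocessing $G$ and $T$, the values $Z_e(w)$
for all $e\in E$ can be computed in $O(m\log n)$ time for any given $w$. In
parallel, the preprocessing and each evaluation take $\tO(m)$ work and
polylogarithmic depth.
\end{lemma}

Here we assume that $G$ is simple, so that $\log m=O(\log n)$. We prove the
lemma by building a small circuit for $Z$ and then differentiating it.

\subsection{A sparse description of the cut weights}

For an edge $e=\{i,j\}$, let
$\chi_e=\ones_i+\ones_j-2\cdot\ones_{\lca(i,j)}\in\mathbb{Z}^V$, where $\lca$
denotes the least common ancestor in $T$. The set $D(u)$ contains $\lca(i,j)$
exactly when it contains both $i$ and $j$. So $\chi_e(D(u))$ is $1$ if
$e\in\partial(D(u))$ and is $0$ otherwise. In particular, if $e(v)$ is the
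parent edge of $v$, then $\chi_{e(v)}(D(u))$ is $1$ if $u=v$ and is $0$
otherwise. Define
\[
  d_u=w\bigl(\partial(D(u))\bigr),\qquad
  Q=2\sum_{e\in E}w_e\,\chi_e\chi_e^\top
    -\sum_v d_v\,\chi_{e(v)}\chi_{e(v)}^\top.
\]
Let $P\subseteq V\times V$ be the union of the supports of the matrices
$\chi_e\chi_e^\top$. We call its members \emph{points}. The set $P$ does not
depend on $w$, it contains the support of $Q$, and $|P|\le9m$.

\begin{lemma}\label{lem:sparse}
For all $u,v$ we have
$w(C_{uv})=d_u+d_v-\sum_{i\in D(u),\,j\in D(v)}Q_{ij}$.
\end{lemma}

\begin{proof}
If $u\ne v$, the sum equals
$2w\bigl(\partial(D(u))\cap\partial(D(v))\bigr)$, and $C_{uv}$ is the
symmetric difference of $\partial(D(u))$ and $\partial(D(v))$. If $u=v$, the
sum equals $2d_u-d_u$, so the right side is $d_u$.
\end{proof}

Put $a_u=e^{-d_u}$, and put $b_p=e^{Q_{ij}}$ for each point $p=(i,j)$. For
$X\subseteq P$ let
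\[
  F(X)=\sum_v a_v\prod_{p=(i,j)\in X\,:\,j\in D(v)}b_p.
\]
By Lemma~\ref{lem:sparse},
\begin{equation}\label{eq:Z}
  Z=\sum_u a_u\,F(X_u),\qquad\text{where }X_u=\{(i,j)\in P:i\in D(u)\}.
\end{equation}

Each $d_u$ is the sum of the vector $\sum_ew_e\chi_e$ over $D(u)$, and $D(u)$
is an interval in preorder. Using prefix sums, the map from $w$ to $d$ and
the entries of $Q$ on $P$ is therefore a linear circuit of size $O(m)$ and
depth $O(\log n)$. It remains to evaluate $F$ on the $n-1$ sets $X_u$. These
sets form a laminar family, which lets the evaluations share most of their
work.

\subsection{Pieces and summaries}

Form a rooted tree $T'$ from $T$ as follows. Attach each point $(i,j)$ as a
new leaf below $j$. Then insert dummy nodes so that every node has at most
two children. The tree $T'$ has $O(m)$ nodes. Write $k\preceq v$ if $k$ is a
descendant of $v$ in $T'$, possibly $v$ itself. For $v\in V$ and a point
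$p=(i,j)$, we have $p\preceq v$ exactly when $j\in D(v)$. Set $a_v=0$ when
$v$ is the root, a point or a dummy node.

A \emph{piece} is a connected set $R$ of nodes of $T'$. Its \emph{boundary
edges} are the edges of $T'$ with exactly one end in $R$. The next lemma is
standard, and we include its short proof.

\begin{lemma}\label{lem:pieces}
The tree $T'$ can be split recursively into single nodes, each split deleting
one edge of a piece, so that the recursion has depth $O(\log n)$ and every
piece has at most four boundary edges.
\end{lemma}

\begin{proof}
All degrees in $T'$ are at most three. Let $R$ be a piece with $|R|\ge2$.

If $R$ has at most three boundary edges, take a centroid of $R$ and delete
the edge joining it to the largest component that its removal would leave.
That component has between $\lceil(|R|-1)/3\rceil\ge|R|/4$ and $|R|/2$ nodes.
So both parts have at most $3|R|/4$ nodes and at most four boundary edges.

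If $R$ has four boundary edges, consider the smallest subtree of $T'$ that
contains their four outer ends. It has four leaves, and hence exactly two
nodes of degree three. The path between these two nodes lies in $R$, and any
edge of it separates two of the leaves from the other two. Delete such an
edge. Both parts then have three boundary edges.

Thus the size falls by a factor of at least $4/3$ in every two levels.
\end{proof}

Fix this recursion. Let $H(R)$ be the set of nodes outside $R$ whose parent
is in $R$, so that $|H(R)|\le4$. Associate an indeterminate $\xi_k$ with each
node $k$. The \emph{summary} of a set $X\subseteq P$ on $R$ is the pair
\[
  \pi_R(X)=\prod_{p\in X\cap R}b_p,\qquad
  f_R(X)=\sum_{v\in R}a_v\prod_{\substack{p\in X\cap R\\p\preceq v}}b_p
  \prod_{\substack{k\in H(R)\\k\preceq v}}\xi_k.
\]
The polynomial $f_R(X)$ is multilinear in at most four indeterminates, so a
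summary consists of at most $17$ numbers. It depends on $X$ only through
$X\cap R$. When $R$ is a single node, each of these numbers is $0$, $1$ or
one of the inputs $a_v,b_p$. When $R$ is all of $T'$, we have $f_R(X)=F(X)$.

\begin{lemma}\label{lem:merge}
If $R$ is split into $R_1$ and $R_2$, then the summary of $X$ on $R$ can be
computed from its summaries on $R_1$ and $R_2$ by $O(1)$ additions and
multiplications.
\end{lemma}

\begin{proof}
Let $R_2$ be the lower part, and let $k$ be its top node. Then $k\in H(R_1)$
and $H(R)=(H(R_1)\setminus\{k\})\cup H(R_2)$. A node of $R_2$ has no
descendant in $R_1$ or in $H(R_1)\setminus\{k\}$. A node of $R_1$ is an
ancestor of every node of $R_2\cup H(R_2)$ if it is an ancestor of $k$, and
of none of them otherwise. Hence $\pi_R=\pi_{R_1}\pi_{R_2}$, and $f_R$ is the
sum of $f_{R_2}$ and the polynomial obtained from $f_{R_1}$ by the
substitution
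\[
  \xi_k\ \longleftarrow\ \pi_{R_2}\prod_{k'\in H(R_2)}\xi_{k'}.\qedhere
\]
\end{proof}

\subsection{The circuit and its gradient}

\begin{lemma}\label{lem:circuit}
The right side of \eqref{eq:Z}, as a polynomial in the $a_u$ and $b_p$, is
computed by a circuit of size $O(m\log n)$ and depth $O(\log n)$ that uses
only binary additions, binary multiplications and the constants $0$ and $1$.
The circuit can be built in $O(m\log^2n)$ time, or with $\tO(m)$ work and
polylogarithmic depth.
\end{lemma}

\begin{proof}
A \emph{state} is a pair $(R,X_u\cap R)$, where $R$ is a piece of the
recursion and $u$ is a non-root vertex. Different vertices may give the same
state. For fixed $R$, the sets $X_u\cap R$ form a laminar family of subsets
of $R$. Such a family has at most $2|R|$ distinct members, counting the empty
set. The pieces at one level of the recursion are disjoint. So there are
$O(m)$ states per level and $O(m\log n)$ states in all.

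The circuit computes one summary for each state. If $R$ is split into $R_1$
and $R_2$, then Lemma~\ref{lem:merge} computes the summary for $(R,X)$ with
$O(1)$ gates from those for $(R_1,X\cap R_1)$ and $(R_2,X\cap R_2)$, which
are also states. The states of the top piece give all the values $F(X_u)$.
A balanced sum of the products $a_uF(X_u)$ gives $Z$. This proves the bounds
on size and depth.

To build the circuit, sort the points by the preorder number in $T$ of their
first coordinate. Each $X_u$ is an interval of this list. So each state of
$R$ is an interval of the sorted list of $P\cap R$, and we store it by its
endpoints, with one special name for the empty interval. Process the
recursion one level at a time, from the top. In each piece, count the nodes
and boundary edges on either side of each edge, and choose a split with the
guarantees in the proof of Lemma~\ref{lem:pieces}. Divide the sorted list
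between the two parts, map each interval to its two sub-intervals by prefix
counts, and identify equal intervals by sorting. One level takes
$O(m\log n)$ time. These steps, as well as the least common ancestors and the
construction of $T'$, use only sorting, prefix sums, range minima and Euler
tours \cite{TV85}. They therefore take $\tO(m)$ work and polylogarithmic
depth.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:oracle}]
Compose the linear circuit for $(d,Q)$, one layer of exponentials, and the
circuit of Lemma~\ref{lem:circuit}. The result computes $Z(w)$ with size
$O(m\log n)$ and depth $O(\log n)$. Evaluate it, and then apply the chain
rule from the output back to the inputs \cite{BS83}. The derivative of $Z$
with respect to a gate is a sum with one term for each wire leaving the gate,
and each term costs $O(1)$ operations. This yields all the derivatives
$\partial Z/\partial w_e=-Z_e(w)$ in $O(m\log n)$ time. With balanced sums,
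the depth is $O(\log^2n)$.
\end{proof}

\section{Assembling the algorithm: Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

It suffices to find a cover of cost at most $(1+\eps)\,\opt$ and double it.

\paragraph{Preprocessing.}
Discard loops, and keep only a cheapest edge from each parallel class. Let
$B_0$ be the cost of a minimum spanning tree. Delete all edges of cost above
$B_0$. This does not change $\opt$, because the weight of such an edge can be
moved to the tree path between its ends.

Next, round each cost up to a multiple of $\eps B_0/(6m)$. An optimal cover
has all coordinates at most $1$, so by Lemma~\ref{lem:mst} the optimum grows
by at most $\eps B_0/6\le(\eps/3)\,\opt$. Since $(1+\eps/3)^2\le1+\eps$, it
is enough to find a $(1+\eps/3)$-approximate cover for the new costs. After
rescaling, these costs are integers between $1$ and $\lceil6m/\eps\rceil$.
From now on $c$, $\opt$ and the minimum spanning tree cost $B$ refer to the
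new costs.

The LP has a formulation of polynomial size using flows. It can therefore be
solved exactly in $O((n\log(2/\eps))^a)$ time for some constant $a$. If
$\eps\le n^{-2a}$, this is $O(1/\eps)$ and we are done. So assume that
$\eps>n^{-2a}$. Then $B$ and $1/\eps$ are polynomially bounded in $n$.

\paragraph{The rounds.}
Let $\rho_j=(9/10)^j$, and let $J=O(\log(2/\eps))$ be the least index with
$\rho_J\le\eps/3$. Let $y^{(0)}$ be the indicator vector of a minimum
spanning tree. For $j=0,\dots,J-1$, run a round on $y^{(j)}$ with parameter
$\rho_j$, and call the result $y^{(j+1)}$. The output is $y^{(J)}$.

Step~2 of round $j$ is carried out as follows. Root the trees
$T_1,\dots,T_h$ arbitrarily. Let $A$ have one row for each triple $(k,u,v)$,
where $1\le k\le h$ and $u,v$ are non-root vertices of $T_k$, and set
\[
  A_{(k,u,v),e}=\begin{cases}
    B/c_e&\text{if }e\in C^{T_k}_{uv},\\ 0&\text{otherwise.}
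  \end{cases}
\]
This matrix has $N=h(n-1)^2$ rows, and its entries are at most $W=B$. It is
never written down. Under the change of variables $z_e=By_e/c_e$, we have
$\ip{c}{z}=B|y|$, and $Ay\ge\ones$ says that $z(C)\ge1$ for every cut $C$
that $2$-respects one of the trees. Every cover satisfies these constraints,
so $\val(A)\le\opt/B\le1$. We apply Theorem~\ref{thm:solver} with
$\delta_j=\rho_j/40$. The resulting $z$ satisfies the constraints, and by
Lemma~\ref{lem:mst},
\[
  \ip{c}{z}\le\opt+10\delta_jB\le(1+\rho_j/2)\,\opt.
\]

To answer a query $(s,w)$, put $w'_e=Bw_e/c_e$. Then
\[
  \bigl(A^\top\exp(s\ones-Aw)\bigr)_e
  =\frac{B}{c_e}\,e^s\sum_{k=1}^hZ^{T_k}_e(w'),
\]
where $Z^{T_k}_e$ is the function $Z_e$ for the tree $T_k$. So the query is
answered by one evaluation from Lemma~\ref{lem:oracle} for each tree.

\paragraph{Correctness and probability of failure.}
By Lemma~\ref{lem:mst}, $y^{(0)}$ is a cover of cost at most
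$(1+\rho_0)\,\opt$. By Lemma~\ref{lem:round} and induction, $y^{(j)}$ costs
at most $(1+\rho_j)\,\opt$, whichever trees are drawn. The same lemma shows
that $y^{(J)}$ is a cover if all $J$ calls to Theorem~\ref{thm:karger}
succeed. These calls are the only randomized steps, and each uses fresh
random bits. Since $J=O(\log n)$, a union bound shows that they all succeed
with high probability.

\paragraph{Running time.}
Each round spends $O(m\log^3n)$ time to compute its $O(\log n)$ trees and
build their circuits. Over all rounds this is $O(m\log^3n\log(2/\eps))$. The
numbers $N$, $W$ and $1/\delta_j$ are polynomially bounded in $n$, so round
$j$ makes $O(\log^2n/\rho_j)$ queries. The sum $\sum_{j<J}1/\rho_j$ is
geometric and is $O(1/\eps)$. Hence there are $O(\log^2n/\eps)$ queries in
all. Each takes $O(hm\log n)=O(m\log^2n)$ time. The total time is
$O(m\log^4n/\eps)$.

In parallel, the preprocessing (using Bor\r{u}vka's spanning tree algorithm),
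the setup of each round, and each iteration all take $\tO(m)$ work and
polylogarithmic depth. This gives $\tO(m/\eps)$ work and $\tO(1/\eps)$ depth,
and completes the proof of Theorem~\ref{thm:main}.\qed

\begin{remark}\label{rem:dense}
By Lemma~\ref{lem:sparse}, two-dimensional prefix sums give the whole table
of values $w(C_{uv})$ in $O(n^2)$ operations. So $Z$ also has a circuit of
size $O(n^2)$. With this circuit the algorithm runs in $O(n^2\log^3n/\eps)$
time, which is the better bound for an explicitly given metric.
\end{remark}

\begin{remark}
The bound on the cost holds on every run, and only feasibility can fail.
Feasibility can be checked by the deterministic $\tO(m)$-time minimum cut
algorithm of Henzinger, Li, Rao and Wang \cite{HLRW24}. Repeating on failure
gives an algorithm that is always correct and takes $\tO(m/\eps)$ expected
time.
\end{remark}

\begin{thebibliography}{99}\small

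\bibitem{Ali26} S.~Alipour. Semi-streaming estimation of the Held--Karp bound
and graph-metric TSP cost. arXiv:2610.18705, 2026.

\bibitem{AO15} Z.~Allen-Zhu and L.~Orecchia. Nearly-linear time positive LP
solver with faster convergence rate. In \emph{STOC}, 2015.

\bibitem{AHLT05} S.~Alstrup, J.~Holm, K.~de~Lichtenberg and M.~Thorup.
Maintaining information in fully dynamic trees with top trees.
\emph{ACM Trans. Algorithms}, 1(2), 2005.

\bibitem{BS83} W.~Baur and V.~Strassen. The complexity of partial
derivatives. \emph{Theoret. Comput. Sci.}, 22, 1983.

\bibitem{CHN22} P.~Chalermsook, C.-C.~Huang, D.~Nanongkai, T.~Saranurak,
P.~Sukprasert and S.~Yingchareonthawornchai. Approximating
$k$-edge-connected spanning subgraphs via a near-linear time LP solver. In
\emph{ICALP}, 2022. arXiv:2205.14978.

\bibitem{CP16} A.~Chambolle and T.~Pock. On the ergodic convergence rates of
a first-order primal-dual algorithm. \emph{Math. Program.}, 159, 2016.

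\bibitem{CQ17} C.~Chekuri and K.~Quanrud. Approximating the Held--Karp bound
for metric TSP in nearly linear time. In \emph{FOCS}, 2017.
arXiv:1702.04307.

\bibitem{DFJ54} G.~Dantzig, R.~Fulkerson and S.~Johnson. Solution of a
large-scale traveling-salesman problem. \emph{Oper. Res.}, 2(4), 1954.

\bibitem{DK26} J.~Diakonikolas and G.~Kornowski. Nearly-tight oracle
complexity of packing and covering linear programs. arXiv:2611.30805, 2026.

\bibitem{FLLK22} G.~Farina, C.-W.~Lee, H.~Luo and C.~Kroer. Kernelized
multiplicative weights for 0/1-polyhedral games: Bridging the gap between
learning in extensive-form and normal-form games. In \emph{ICML}, 2022.

\bibitem{GMW20} P.~Gawrychowski, S.~Mozes and O.~Weimann. Minimum cut in
$O(m\log^2n)$ time. In \emph{ICALP}, 2020.

\bibitem{GB93} M.~X.~Goemans and D.~J.~Bertsimas. Survivable networks, linear
programming relaxations and the parsimonious property.
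\emph{Math. Program.}, 60, 1993.

\bibitem{HK70} M.~Held and R.~M.~Karp. The traveling-salesman problem and
minimum spanning trees. \emph{Oper. Res.}, 18(6), 1970.

\bibitem{HLRW24} M.~Henzinger, J.~Li, S.~Rao and D.~Wang. Deterministic
near-linear time minimum cut in weighted graphs. In \emph{SODA}, 2024.

\bibitem{Kar00} D.~R.~Karger. Minimum cuts in near-linear time.
\emph{J. ACM}, 47(1), 2000.

\bibitem{KKO21} A.~R.~Karlin, N.~Klein and S.~Oveis~Gharan. A (slightly)
improved approximation algorithm for metric TSP. In \emph{STOC}, 2021.

\bibitem{Kha04} R.~Khandekar. \emph{Lagrangian relaxation based algorithms
for convex programming problems}. PhD thesis, IIT Delhi, 2004.

\bibitem{KWY25} Z.~K.~Koh, O.~Weinstein and S.~Yingchareonthawornchai.
Approximating the Held--Karp bound for metric TSP in nearly linear work and
polylogarithmic depth. In \emph{STOC}, 2025. arXiv:2411.14745.

\bibitem{MR85} G.~L.~Miller and J.~H.~Reif. Parallel tree contraction and its
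application. In \emph{FOCS}, 1985.

\bibitem{MMP90} C.~L.~Monma, B.~S.~Munson and W.~R.~Pulleyblank.
Minimum-weight two-connected spanning networks. \emph{Math. Program.}, 46,
1990.

\bibitem{MN20} S.~Mukhopadhyay and D.~Nanongkai. Weighted min-cut:
Sequential, cut-query, and streaming algorithms. In \emph{STOC}, 2020.

\bibitem{PST95} S.~A.~Plotkin, D.~B.~Shmoys and \'E.~Tardos. Fast
approximation algorithms for fractional packing and covering problems.
\emph{Math. Oper. Res.}, 20(2), 1995.

\bibitem{RS13} A.~Rakhlin and K.~Sridharan. Optimization, learning, and games
with predictable sequences. In \emph{NIPS}, 2013.

\bibitem{TW03} E.~Takimoto and M.~K.~Warmuth. Path kernels and multiplicative
updates. \emph{J. Mach. Learn. Res.}, 4, 2003.

\bibitem{TV85} R.~E.~Tarjan and U.~Vishkin. An efficient parallel
biconnectivity algorithm. \emph{SIAM J. Comput.}, 14(4), 1985.

\bibitem{WRM16} D.~Wang, S.~Rao and M.~W.~Mahoney. Unified acceleration
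method for packing and covering problems via diameter reduction. In
\emph{ICALP}, 2016.

\end{thebibliography}

\appendix

\section{Numerical precision}\label{app:precision}

The numbers $e^{-w(C)}$ can be exponentially small in $1/\eps$. We check that
this hides no further factor of $1/\eps$ in the cost of arithmetic. As in
Section~\ref{sec:proof}, the costs and $1/\eps$ are polynomially bounded in
$n$. Use floating point numbers with relative rounding error $\mu=n^{-\gamma}$
for a large constant $\gamma$. Call an error \emph{small} if it is at most
$n^{O(1)}\mu$, where the exponent does not depend on $\gamma$.

\paragraph{The oracle.}
Assume inductively that the earlier answers were $\delta$-accurate. By
Theorem~\ref{thm:solver}, $|s|$, $\|w\|_\infty$ and $|x|$ are polynomially
bounded. Hence $s$, $w$, $d$ and $Q$ are computed with small additive error,
and $e^s$, $a_u$ and $b_p$ with small relative error.

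The circuit of Lemma~\ref{lem:circuit} only adds and multiplies nonnegative
numbers. Each level increases the relative error by at most a constant factor
plus $O(\mu)$, and there are $O(\log n)$ levels. So every gate has small
relative error. In the backward pass through this circuit, each derivative is
a sum of polynomially many nonnegative terms. Each term is an earlier
derivative, possibly multiplied by the value of a gate. These derivatives
therefore have small relative error too. The same inductions show that the
logarithm of every nonzero value is polynomially bounded in absolute value,
so exponents have $O(\log n)$ bits.

The polynomial \eqref{eq:Z} has nonnegative coefficients and degree at most
two in each variable. Hence each of the numbers
\[
  e^sa_u\frac{\partial Z}{\partial a_u},\qquad
  e^sb_p\frac{\partial Z}{\partial b_p}
\]
lies between $0$ and $2e^sZ\le2|x|$, and so has small additive error. The
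loads are obtained from these numbers by the backward pass through the linear
circuit, followed by a sum over the trees and multiplication by $B/c_e$.
Cancellation can occur here, but the additive error stays small. For large
$\gamma$ it is below $\delta/2$.

\paragraph{The iterates.}
The endpoint $\theta$ is a rational number with $O(\log n)$ bits and is stored
exactly. A small relative error in $y^{t-1}_e\exp(\eta(\ell^t_e-1))$ has the
same effect as an exact update in which $\ell^t_e$ is changed by a small
amount. For large $\gamma$ this change is below $\delta/2$. The stored
iterates are then those of an exact run with a $\delta$-accurate oracle, and
Theorem~\ref{thm:solver} applies to them.

Finally, round upward when averaging the iterates, changing variables and
mixing. This preserves every covering constraint. Over the $O(\log n)$ rounds
it increases the cost by a small relative amount, which is absorbed by
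running the algorithm with $\eps/2$ in place of $\eps$.

\end{document}
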